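\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand\lra{\longrightarrow}
\newcommand\B{\mathrm{B}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Gl{\mathrm{GL}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\Homeo{\mathrm{Homeo}}
\newcommand\Top{\mathrm{Top}}
\newcommand\Bun{\mathrm{Bun}}
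\newcommand\Sect{\mathrm{Sect}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\ev{\mathrm{ev}}
\newcommand{\hcoker}{/\!\!/}

\title{Inverting the Euler class of foliated sphere bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $H^*(\B\SO(2n);\bQ)$ injects into the rational group cohomology of $\Diff_+(\bS^{2n-1})$ for every $n$, which Prigge proved for $n=2$. For $n\geq 3$ we show that the Euler class and all the infinitely many topological Pontrjagin classes are algebraically independent there. The main step is a localisation theorem: after inverting the Euler class, $\Diff_+(\bS^{2n-1})$ has the same rational cohomology as a discrete group and as a topological group.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected oriented smooth manifold of dimension $d\geq 1$, and write $\Diff^\delta_+(M)$ for its group of orientation preserving diffeomorphisms made discrete. We ask which characteristic classes of $M$-bundles survive on foliated bundles, that is, under the map
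\[\eta\colon \B\Diff^\delta_+(M)\lra \B\Diff_+(M).\]
Cohomology has rational coefficients unless others are shown. Haefliger's classifying space for transversely oriented foliations of codimension $d$ comes with a map $\nu\colon \B\mathrm{S}\Gamma_d\to\B\Gl_d^+(\bR)$ whose homotopy fibre is $d$-connected \cite{Hae71}. Let $\gamma_d$ be the universal oriented vector bundle and $\Bun(TM,\nu^*\gamma_d)$ the space of orientation preserving bundle maps. Nariman's equivariant form of the Mather--Thurston theorem \cite[Cor.\,2.5]{Nar25} provides an acyclic map
\begin{equation}\label{MT}
\B\Diff^\delta_+(M)\lra \Bun(TM,\nu^*\gamma_d)\hcoker\Diff_+(M)
\end{equation}
over $\B\Diff_+(M)$. So $\eta^*$ can be studied on the homotopy quotient.

The fibrewise open cone on an oriented $\bS^{2n-1}$-bundle is an $\bR^{2n}$-bundle. Its Euler class and topological Pontrjagin classes define
\[e,p_1,p_2,\ldots\in H^*(\B\Homeo_+(\bS^{2n-1})),\]
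and we use the same names for their pullbacks. Morita \cite{Mor84} proved that no power of $e$ vanishes in $H^*(\B\Diff_+^\delta(\bS^1))$. Nariman \cite[Thm 1.2]{Nar25} used the free circle action to prove that no monomial in $e,p_1,\ldots,p_{n-1}$ vanishes in $H^*(\B\Diff_+^\delta(\bS^{2n-1}))$, and left open whether these classes are algebraically independent. Prigge \cite{Pri24} showed that they are for $n=2$ and posed the question for all $n$.

The classes $p_i$ with $i\geq n$ were studied by Galatius and Randal-Williams \cite[\S1]{GRW23}. They proved that $e,p_1,p_2,\ldots$ are algebraically independent in $H^*(\B\Diff_+(\bS^{2n-1}))$ for $n\geq 5$, and in $H^*(\B\Diff_+^\delta(\bS^{2n-1});\bZ)\otimes\bQ$ for $n\geq3$. The second result is detected on finite groups. As Nariman points out, it says nothing about the rational cohomology of the discrete group, whose homology need not be finitely generated.

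We determine all relations among these classes for all odd spheres. The basic result holds for any $M$.

\begin{thm}\label{MAIN}
Let $a\in H^*(\B\Diff_+(M))$ be a class of even degree whose pullback to the total space of the universal $M$-bundle is zero. Then $\eta$ induces an isomorphism
\[H^*(\B\Diff_+(M))[a^{-1}]\cong H^*(\B\Diff^\delta_+(M))[a^{-1}].\]
In particular, this holds for $M=\bS^{2n-1}$ and $a=e$, for every $n\geq1$.
\end{thm}

\begin{cor}\label{linear}
For every $n\geq 1$ the ring $H^*(\B\SO(2n))=\bQ[e,p_1,\ldots,p_{n-1}]$ injects into $H^*(\B\Diff_+^\delta(\bS^{2n-1}))$. Moreover,
\[H^*(\B\Diff_+^\delta(\bS^{3}))[e^{-1}]=\bQ[e^{\pm1},p_1].\]
\end{cor}
\begin{proof}
If a polynomial $R$ in $e,p_1,\ldots,p_{n-1}$ lies in the kernel of $\eta^*$, then by Theorem \ref{MAIN} some $e^lR$ is zero in $H^*(\B\Diff_+(\bS^{2n-1}))$. Restricting to $\B\SO(2n)$ gives $R=0$. For the last claim use $\Diff_+(\bS^3)\simeq\SO(4)$ \cite{Hat83}.
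\end{proof}

For $n\leq2$ we have $\Diff_+(\bS^{2n-1})\simeq \SO(2n)$, so the relations are generated by $p_n=e^2$ and $p_i=0$ for $i>n$. In all other dimensions there are none.

\begin{thm}\label{independence}
For every $n\geq3$ the map
\[\bQ[e,p_1,p_2,p_3,\ldots]\lra H^*(\B\Diff_+^\delta(\bS^{2n-1});\bQ)\]
is injective.
\end{thm}

Thus every nonzero homogeneous polynomial in these classes gives a nonzero characteristic number of some smooth foliated $\bS^{2n-1}$-bundle over a closed manifold. For $\bS^5$ and $\bS^7$ this goes beyond \cite{GRW23} even if one forgets the foliation.

Prigge deduces his result from the case of $T^2$ acting on $\bS^3$ of the following statement \cite[Thm 1.1]{Pri24}. The case of a free action is due to Nariman \cite[Sect.\,3]{Nar25}.

\begin{thm}\label{torus}
Let a torus $T$ act smoothly and nontrivially on $M$. Then
\[H^*(\B T)\lra H^*(\Bun(TM,\nu^*\gamma_d)\hcoker T)\]
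is injective if and only if the action has no fixed point.
\end{thm}

\begin{rem}
By Theorem \ref{MAIN}, each class in the kernel of $\eta^*$ for $\bS^{2n-1}$ is annihilated by a power of $e$. We do not know whether this kernel is zero when $n\geq 3$. Nor do we determine the relations for even spheres, where $e=0$ and Pontrjagin monomials of degree greater than $2d$ vanish \cite{Nar25}. The volume preserving analogue of Theorem \ref{independence} is false, by a theorem of Maruyama \cite[Thm 1.5]{Mar26}.
\end{rem}

The proof of Theorem \ref{MAIN} does not look for fixed points in the space of bundle maps. Once $a$ is inverted, the total space of the universal bundle has the cohomology of the empty set, and over the empty set any fibration has exactly one section. We make this precise for section spaces with highly connected fibres. The model is Goodwillie's theorem \cite{Goo85} that the localised $S^1$-equivariant cohomology of the free loop space of a simply connected space is that of a point. Since $\B\mathrm{S}\Gamma_d$ is far from being of finite type, we replace Haefliger's algebraic model of section spaces \cite{Hae82} by a fibrewise approximation with symmetric powers.

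The same argument applies in smoothing theory, so Theorem \ref{independence} can be checked on actions by homeomorphisms. We use circle actions on the join of a Seifert fibred homology $3$-sphere with a linear sphere. Closely related actions on $\bS^5$ are familiar from the Montgomery--Yang problem (see \cite{Kol08}). We compute their Pontrjagin classes by coning off, applying the signature theorem and localising to fixed points. This is the method that \cite{GRW23} applies to finite cyclic groups.

\section{Main result}
We work with spaces up to weak equivalence and replace maps by fibrations when needed. Let $\pi\colon E\to B$ be a fibration whose fibres $E_b$ are equivalent to finite CW complexes of dimension at most $d$, where $d\geq1$. For a fibration $Z\to E$, let $\Sect_\pi(Z)\to B$ be the fibration whose fibre over $b$ is the space of sections of $Z$ over $E_b$. It comes with an evaluation map $\ev\colon E\times_B\Sect_\pi(Z)\to Z$ over $E$. Fix a class $a\in H^*(B)$ of even degree with $\pi^*a=0$.

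\begin{prop}\label{localisation}
If the fibres of $Z\to E$ are $d$-connected, then
\[H^*(B)[a^{-1}]\lra H^*(\Sect_\pi(Z))[a^{-1}]\]
is an isomorphism.
\end{prop}

We use the stable $\infty$-category $\cD(B)$ of local systems of rational chain complexes on $B$, with the stalkwise tensor product and unit $\bQ$. For $K\in\cD(B)$ put $h^i(K)=[K,\bQ[i]]$. These groups form a graded $H^*(B)$-module. If the stalks of $K$ have no homology in degrees $\leq k$, then $h^i(K)=0$ for $i\leq k$. A fibration $Y\to B$ has a local system $C(Y)$ of fibrewise chains, with an augmentation $C(Y)\to\bQ$, and $h^*(C(Y))=H^*(Y)$. The pullback $\pi^*\colon\cD(B)\to\cD(E)$ has a right adjoint $\pi_*$, whose stalk at $b$ is given by derived sections over $E_b$.

The class $a$ is a map $\bQ\to\bQ[|a|]$. We say that \emph{$a$ kills $K$} if $a\otimes\mathrm{id}_K$ is null. In that case $a$ kills $K\otimes K'$ for every $K'$, and it annihilates the module $h^*(K)$. The hypothesis $\pi^*a=0$ enters only through the fact that
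\begin{equation}\label{kills}
a\text{ kills }\pi_*J\text{ for every }J\in\cD(E).
\end{equation}
Indeed, the adjoint of $a\otimes\mathrm{id}_{\pi_*J}$ factors through $\pi^*a\otimes\mathrm{id}_{\pi^*\pi_*J}=0$.

\begin{lem}\label{linearisation}
Suppose that the fibres of $Z\to E$ are Eilenberg--Mac\,Lane spaces in degree $j>d$, and put $X=\Sect_\pi(Z)$. Then each $X_b$ is equivalent to a connected topological abelian group, and the augmentation factors as
\[C(X)\overset{u}{\lra}P\overset{\epsilon}{\lra}\bQ\]
with the following properties.
\begin{enumerate}[(i)]
\item The fibre $K$ of $\epsilon$ is killed by $a$, and its stalks have homology only in positive degrees.
\item The composite $\pi_i(X_b)\otimes\bQ\to H_i(X_b)\to H_i(P_b)$ is an isomorphism for all $b\in B$ and $i\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
The $j$-th homotopy groups of the fibres form a local system $V$ on $E$. Let $J=\tau_{\leq j}C(Z)\in\cD(E)$ be the stalkwise truncation. By the Hurewicz theorem, the fibre of the augmentation $J\to\bQ$ is $(V\otimes\bQ)[j]$. Define
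\[P=\pi_*J\times_{\pi_*\bQ}\bQ,\]
using the unit $\bQ\to\pi_*\bQ$, and let $\epsilon$ be the second projection. Evaluation gives a map $\pi^*C(X)\to C(Z)\to J$ compatible with the augmentations, and by adjunction we obtain $u$. We have $K=\pi_*(V\otimes\bQ)[j]$, which $a$ kills by \eqref{kills}. Also
\[H_i(K_b)=H^{j-i}(E_b;V\otimes\bQ),\]
which is zero for $i\leq0$ because $j>d$. This proves (i).

Since $H^{j+1}(E_b;V)=0$, the fibration $Z$ has a section over $E_b$. A section identifies it with the bundle of topological abelian groups $K(V,j)$. Hence $X_b$ is equivalent to a topological abelian group with $\pi_i(X_b)=H^{j-i}(E_b;V)$, and in particular it is connected. The map $X_b\to\Omega^\infty P_b$ adjoint to $u_b$ is obtained by taking sections of the fibrewise Hurewicz map $Z\to\Omega^\infty J$. On $\pi_j$ of the fibres the latter is $V\to V\otimes\bQ$. So the map in (ii) is the change of coefficients
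\[H^{j-i}(E_b;V)\otimes\bQ\lra H^{j-i}(E_b;V\otimes\bQ),\]
which is bijective as $E_b$ is a finite complex.
\end{proof}

\begin{lem}\label{onestep}
In the situation of Lemma \ref{linearisation}, the map $H^*(B)[a^{-1}]\to H^*(X)[a^{-1}]$ is an isomorphism.
\end{lem}
\begin{proof}
For $k\geq1$ let $S^kP$ be the summand of $P^{\otimes k}$ split off by averaging over the symmetric group. The fibrewise diagonal of $X$ defines
\[u_k\colon C(X)\lra C(X)^{\otimes k}\xrightarrow{u^{\otimes k}}P^{\otimes k}\lra S^kP,\]
and the composite of $u_k$ with the restriction of $\epsilon^{\otimes k}$ is the augmentation. We get maps of $H^*(B)$-modules
\begin{equation}\label{factor}
H^*(B)\lra h^*(S^kP)\overset{u_k^*}{\lra} H^*(X).
\end{equation}

The first map is an isomorphism after inverting $a$. Indeed, $\epsilon^{\otimes k}$ is a composite of $k$ maps with fibres $K\otimes P^{\otimes l}$, $0\leq l<k$, and $a$ kills all of these. So $H^*(B)\to h^*(P^{\otimes k})$ is an isomorphism after inverting $a$, and we may pass to invariants under the symmetric group.

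The second map is bijective in degrees $\leq k$. To see this, fix $b$ and put $U=\pi_*(X_b)\otimes\bQ$. By \cite[Appendix]{MM65}, which needs no finiteness assumption, $H_*(X_b)$ is the graded symmetric algebra $\bigoplus_{l\geq0}\Sym^lU$ with $U$ primitive. Lemma \ref{linearisation} identifies $H_*(P_b)$ with $\bQ\oplus U$ in such a way that $u_*$ is the counit plus a retraction $\rho\colon\widetilde H_*(X_b)\to U$. Hence
\[H_*(S^kP_b)=\bigoplus_{l\leq k}\Sym^lU.\]
Up to a nonzero factor, the $l$-th component of $(u_k)_*$ is the $l$-fold reduced diagonal followed by $\rho^{\otimes l}$. This vanishes on products of fewer than $l$ primitives, and on $\Sym^lU$ it is a nonzero multiple of the identity. Therefore the restriction of $(u_k)_*$ to $\bigoplus_{l\leq k}\Sym^lU\subset H_*(X_b)$ is triangular and bijective. This subspace contains all homology of degree $\leq k$, because $U$ lies in positive degrees. So the stalks of the cofibre of $u_k$ have no homology in degrees $\leq k+1$, which proves the claim.

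Now apply \eqref{factor} with $k\geq i$. A class in $H^i(X)$ comes from $h^i(S^kP)$, so its product with some power of $a$ comes from $H^*(B)$. A class in $H^i(B)$ that vanishes on $X$ vanishes already in $h^i(S^kP)$, so it is annihilated by a power of $a$.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{localisation}]
Given fibrations $Z\to Z'\to E$, put $X'=\Sect_\pi(Z')$ and let $\pi'\colon E\times_BX'\to X'$ be the pullback of $\pi$. Directly from the definition,
\begin{equation}\label{iterate}
\Sect_\pi(Z)\simeq\Sect_{\pi'}(\ev^*Z)\quad\text{over }X'.
\end{equation}
The fibres of $\ev^*Z\to E\times_BX'$ are fibres of $Z\to Z'$, and the image of $a$ in $H^*(X')$ pulls back to zero along $\pi'$.

Let $Z_j\to E$ be the $j$-th fibrewise Postnikov stage of $Z$, and put $X_j=\Sect_\pi(Z_j)$. Then $Z_d\simeq E$ and $X_d\simeq B$. By \eqref{iterate} and Lemma \ref{onestep}, each $X_j\to X_{j-1}$ with $j>d$ induces an isomorphism after inverting $a$. By obstruction theory the fibres of $\Sect_\pi(Z)\to X_j$ are $(j-d)$-connected, so $H^*(\Sect_\pi(Z))=\operatorname{colim}_jH^*(X_j)$. Localisation commutes with this colimit.
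\end{proof}

\begin{proof}[Proof of Theorems \ref{MAIN} and \ref{torus}]
Let $G$ be $\Diff_+(M)$ or $T$, and let $\pi\colon E=M\hcoker G\to\B G$ be the associated bundle. Let $Z\to E$ be the pullback of $\nu$ along the classifying map of the vertical tangent bundle. Its fibres are $d$-connected. As $\Bun(TM,\gamma_d)$ is weakly contractible, we have
\[\Bun(TM,\nu^*\gamma_d)\hcoker G\simeq\Sect_\pi(Z)\quad\text{over }\B G.\]
Theorem \ref{MAIN} now follows from \eqref{MT} and Proposition \ref{localisation}. The Euler class of a sphere bundle vanishes on the total space by the Gysin sequence.

Suppose that $T$ acts without fixed points. Cover $M$ by finitely many invariant tubular neighbourhoods $O_i$ of orbits $T/H_i$. Since $H_i\neq T$, there is a nontrivial character $\chi_i$ of $T$ that is trivial on $H_i$. The class $c_1(\chi_i)$ vanishes on $O_i\hcoker T\simeq\B H_i$, so $a=\prod_ic_1(\chi_i)$ vanishes on $M\hcoker T$. As $H^*(\B T)$ is a domain and $a\neq0$, Proposition \ref{localisation} gives injectivity.

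Suppose instead that $z$ is a fixed point. The representation $T_zM$ is nontrivial because $M$ is connected, so $p_1(T_zM)\in H^4(\B T)$ is a nonzero sum of squares. Evaluation at $z$ is a map $\Sect_\pi(Z)\to\B\mathrm{S}\Gamma_d$ that pulls back $p_1(\nu^*\gamma_d)$ to the image of $p_1(T_zM)$. By Bott's vanishing theorem \cite{Bot70}, $p_1(\nu^*\gamma_d)^l=0$ for $4l>2d$. So the kernel contains a nonzero power of $p_1(T_zM)$.
\end{proof}

Theorem \ref{independence} needs two more propositions. The first lets us work with homeomorphisms.

\begin{prop}\label{homeo}
For $d=2n-1\geq5$ the map
\[H^*(\B\Homeo_+(\bS^d))[e^{-1}]\lra H^*(\B\Diff_+(\bS^d))[e^{-1}]\]
is an isomorphism.
\end{prop}
\begin{proof}
Let $\pi\colon E\to B=\B\Homeo_+(\bS^d)$ be the universal bundle. Let $Z\to E$ be the pullback of $\B\SO(d)\to\B\mathrm{S}\Top(d)$ along the classifying map of the vertical tangent microbundle. We use three standard facts, valid for $d\geq5$.
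\begin{enumerate}[(i)]
\item Smoothing theory identifies $\B\Diff_+(\bS^d)$, as a space over $B$, with a path component of $\Sect_\pi(Z)$ (\cite[Essay V]{KS77}, \cite[Sect.\,4]{BL74}).
\item The fibre $\Top(d)/\mathrm{O}(d)$ of $Z\to E$ is simply connected, and its homotopy groups in degrees $\leq d$ are finite, as they agree with those of $\Top/\mathrm{O}$ \cite[Essay V, \S5]{KS77}.
\item The group $\Homeo_+(\bS^d)$ is path connected \cite{Kir69}.
\end{enumerate}
Let $Z_d$ be the $d$-th fibrewise Postnikov stage of $Z$, and let $B'$ be the component of $\Sect_\pi(Z_d)$ to which $\B\Diff_+(\bS^d)$ maps. The fibre of $B'\to B$ is connected by (iii), and all its homotopy groups are finite by (ii). It is therefore rationally acyclic, and $H^*(B)\cong H^*(B')$.

The fibres of $Z\to Z_d$ are $d$-connected. So the preimage of $B'$ in $\Sect_\pi(Z)$ is connected, and by (i) it is $\B\Diff_+(\bS^d)$. By \eqref{iterate}, Proposition \ref{localisation} applies to $\B\Diff_+(\bS^d)\to B'$ with $a=e$.
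\end{proof}

Write $H^*(\B S^1)=\bQ[x]$, where $x$ is the Chern class of the standard representation. Let $\cL=1+\cL_1+\cL_2+\cdots$ be the Hirzebruch class. Like the $p_i$, it is defined for topological microbundles through the rational equivalence $\B\mathrm{O}\to\B\Top$. It is stable and multiplicative, and $\bQ[\cL_1,\ldots,\cL_s]=\bQ[p_1,\ldots,p_s]$.

By a \emph{Seifert sphere} we mean an oriented smooth integral homology $3$-sphere $\Sigma$ with a smooth circle action without fixed points. By the double suspension theorem of Edwards and Cannon \cite{Can79}, the join $\Sigma*\bS^1$ is homeomorphic to $\bS^5$. In particular, if $c\Sigma$ is the open cone, then $c\Sigma\times\bR$ is a topological manifold. Thus $(c\Sigma\times\bR)\hcoker S^1\to\B S^1$, with the section given by the cone point and $0\in\bR$, is a microbundle. Let $\cL(\Sigma)\in\bQ[[x^2]]$ be its Hirzebruch class. Let $e(\Sigma)\in\bQ x^2$ be the Euler class of the homology sphere bundle $\Sigma\hcoker S^1\to\B S^1$. It is nonzero by the Gysin sequence, since all stabilisers are finite and so $H^*(\Sigma\hcoker S^1)$ is finite dimensional. We put
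\[F_\Sigma=\cL(\Sigma)/e(\Sigma),\]
which is a form of the Atiyah--Singer invariant of the action \cite[\S7]{AS68}. It changes sign with the orientation. For the unit sphere $\bS^3(v,w)\subset\bC^2$ with weights $v,w\neq0$ it equals $\coth(vx)\coth(wx)$.

For a sequence $m=(m_1,\ldots,m_k)$ put $A_j=m_1\cdots m_j$, with $A_0=1$, and
\begin{equation}\label{Fm}
F_m(x)=\coth^2x+\sum_{j=1}^k\coth(A_{j-1}x)\bigl(\coth(m_jx)-\coth x\bigr).
\end{equation}
Call $m$ \emph{admissible} if it consists of positive integers with $m_j\equiv1\bmod A_{j-1}$ for all $j$. Start with the Hopf action on $\bS^3$, whose orbits have linking number $1$, and apply Lemma \ref{surgery} of the next section $k$ times. This gives, for each admissible $m$, a Seifert sphere $\Sigma_m$ with $F_{\Sigma_m}=F_m$. The coefficient of $x^{-2}$ in \eqref{Fm} telescopes to $1/A_k$. Since $\cL(\Sigma_m)$ has constant term $1$, it follows that
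\[e(\Sigma_m)=A_kx^2,\qquad\cL(\Sigma_m)=A_kx^2F_m(x).\]

\begin{prop}\label{topindep}
For $n\geq3$ the classes $e,p_1,p_2,\ldots$ are algebraically independent in $H^*(\B\Homeo_+(\bS^{2n-1}))$.
\end{prop}
\begin{proof}
Suppose that $R(e,\cL_1,\ldots,\cL_s)=0$ is a homogeneous polynomial relation, with $s\geq1$. Put $k=2s$. Let $m=(m_1,\ldots,m_k)$ be admissible, let $w$ be a positive integer, and let $W=\bC^{n-2}$ have weights $(w,1,\ldots,1)$. The join of $\Sigma_m$ with the unit sphere of $W$ is a $(2n-4)$-fold suspension of $\Sigma_m$, hence homeomorphic to $\bS^{2n-1}$. The diagonal action therefore defines a map $\B S^1\to\B\Homeo_+(\bS^{2n-1})$. The open cone on the join is $c\Sigma_m\times W$, so with the product orientation our classes pull back to
\[e=A_kw\,x^n,\qquad \cL=A_kx^2F_m(x)\cdot wx\coth(wx)\,(x\coth x)^{n-3}.\]
The coefficient $\ell_i(m,w)$ of $x^{2i}$ in this series is a Laurent polynomial in $m_1,\ldots,m_k,w$, and the relation gives
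\begin{equation}\label{relation}
R\bigl(A_kw,\ell_1(m,w),\ldots,\ell_s(m,w)\bigr)=0.
\end{equation}
Every admissible sequence $(m_1,\ldots,m_{j-1})$ has infinitely many admissible extensions $(m_1,\ldots,m_j)$. Treating the variables one at a time from last to first, we see that \eqref{relation} is an identity of Laurent polynomials.

We may thus substitute $m=(t_1,t_1^{-1},\ldots,t_s,t_s^{-1})$ with arbitrary nonzero real numbers $t_j$. Then $A_{2j}=1$ and $A_{2j-1}=t_j$, and \eqref{Fm} becomes
\begin{equation}\label{special}
x^2F_m(x)=\sum_{j=1}^sx^2\coth(t_jx)\coth(x/t_j)-(s-1)\,x^2\coth^2x.
\end{equation}
Write $x\coth x=\sum_l\beta_lx^{2l}$. Here $\beta_l=2^{2l}B_{2l}/(2l)!$ is nonzero for all $l$. The coefficient of $x^{2i}$ in $x^2\coth(tx)\coth(x/t)$ is
\[g_i(t)=\sum_{l=0}^i\beta_l\beta_{i-l}\,t^{4l-2i},\]
which has top degree exactly $2i$. So the derivatives $g_1',\ldots,g_s'$ are linearly independent, and $\det(g_i'(t_j))\neq0$ for some $t_1,\ldots,t_s$. By the inverse function theorem, the coefficients of $x^2,\ldots,x^{2s}$ in \eqref{special} fill a nonempty open subset of $\bR^s$ as the $t_j$ vary. Multiplication by a fixed even power series with constant term $1$ acts on these coefficients by an invertible affine map. Hence \eqref{relation} shows that, for each $w\neq0$, the polynomial $R(w,-)$ vanishes on a nonempty open set. Therefore $R=0$.
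\end{proof}

\begin{proof}[Proof of Theorem \ref{independence}]
Let $R$ be a polynomial in the kernel. By Theorem \ref{MAIN} and Proposition \ref{homeo}, some $e^lR$ vanishes in $H^*(\B\Homeo_+(\bS^{2n-1}))$. Proposition \ref{topindep} gives $R=0$.
\end{proof}

\section{Two facts about Seifert spheres}
It remains to justify the construction of $\Sigma_m$. We first show that $F_\Sigma$ is invariant under suitable cobordisms, and then apply this to a Dehn surgery along an orbit.

\begin{lem}\label{cobordism}
Let $N$ be a compact connected oriented smooth $4$-manifold of signature zero, with a smooth circle action without fixed points. If its oriented boundary is a disjoint union of Seifert spheres $\Sigma_i$, then $\sum_iF_{\Sigma_i}=0$.
\end{lem}
\begin{proof}
Let $\widehat N$ be obtained by attaching a cone, with vertex $z_i$, to each $\Sigma_i$. It is a closed oriented homology manifold of signature zero, and $\widehat N\times\bR$ is a topological manifold. Let $\alpha$ be the Hirzebruch class of the vertical tangent microbundle of $(\widehat N\times\bR)\hcoker S^1\to\B S^1$. We regard $\alpha$ as a class on $\widehat N\hcoker S^1$ and compute its fibre integral $\int\alpha\in\bQ[[x]]$ in two ways.

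For $j\geq0$ the space $Q_j=(\bS^{2j+1}\times_{S^1}\widehat N)\times\CP^2$ is a fibre bundle over $\CP^j$. Its fibre $\widehat N\times\CP^2$ is a closed topological manifold of signature zero. The base is simply connected, so $Q_j$ has signature zero by the theorem of Chern, Hirzebruch and Serre \cite{CHS57}, whose proof is purely cohomological. The tangent microbundle of $Q_j$ is stably the sum of the vertical microbundle above and the pullbacks of $T\CP^j$ and $T\CP^2$. The signature theorem, which holds for topological manifolds, therefore gives
\[\Bigl\langle\cL(T\CP^j)\cdot\int\alpha,\,[\CP^j]\Bigr\rangle=0\qquad\text{for all }j\geq0.\]
By induction on $j$, the coefficient of $x^j$ in $\int\alpha$ is zero. So $\int\alpha=0$.

On the other hand, the complement of the points $z_i$ retracts equivariantly onto $N$, and $H^*(N\hcoker S^1)$ is annihilated by a power of $x$. After inverting $x$, each homogeneous component of $\alpha$ is thus a $\bQ[x^{\pm1}]$-linear combination of the equivariant Thom classes $\theta_i$ of the cones. We orient the cones as subsets of $\widehat N$, so that their boundaries are $-\Sigma_i$. Then $\int\theta_i=1$, and $\theta_i$ restricts to $-e(\Sigma_i)$ at $z_i$ and to zero at the other vertices. As $\alpha$ restricts to $\cL(\Sigma_i)$ at $z_i$, the coefficient of $\theta_i$ in $\alpha$ is $-F_{\Sigma_i}$. Hence $\int\alpha=-\sum_iF_{\Sigma_i}$.
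\end{proof}

\begin{lem}\label{surgery}
Let $\Sigma$ be a Seifert sphere with a free orbit that has linking number $A>0$ with nearby orbits, and let $q=1+rA$ for an integer $r\geq0$. Then there is a Seifert sphere $\Sigma'$ with a free orbit that has linking number $qA$ with nearby orbits, and such that
\[F_{\Sigma'}=F_\Sigma+\coth(Ax)\bigl(\coth(qx)-\coth x\bigr).\]
\end{lem}
\begin{proof}
Write $V(v,w)$ for $S^1\times D^2$ with the product orientation and the action $\lambda\cdot(z,\zeta)=(\lambda^vz,\lambda^w\zeta)$. An invariant tubular neighbourhood of the given orbit is isomorphic to $V(1,0)$. Changing coordinates by $(z,\zeta)\mapsto(z,z^j\zeta)$ identifies it with $V(1,j)$ for any $j$. Choose $j$ so that the longitude $\ell=S^1\times\{1\}$ is null-homologous in the exterior $\Sigma^\circ$. Nearby orbits then link the core $j$ times, so $j=A$ and $\Sigma=\Sigma^\circ\cup V(1,A)$.

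The map
\[\phi\colon\partial V(1,A)\lra\partial V(q,A),\qquad\phi(z,\zeta)=(z\zeta^r,\zeta),\]
is an orientation preserving equivariant diffeomorphism, and it preserves $\ell$. Put $\Sigma'=\Sigma^\circ\cup_\phi V(q,A)$. The group $H_1(\Sigma^\circ;\bZ)\cong\bZ$ is generated by the old meridian $\mu$. The new meridian is $\mu-r\ell$, which also generates it. So $\Sigma'$ is a Seifert sphere.

Since $\gcd(q,A)=1$, the orbits in $V(q,A)$ other than the core are free. Such an orbit links the core $A$ times, because $\ell$ is null-homologous in $\Sigma^\circ$. In its complement, a nearby orbit on a smaller torus is homologous to $q$ times the core. So the two orbits have linking number $qA$.

Let $H(v,w)$ be $D^2\times D^2\subset\bC^2$ with weights $v,w$, so that $V(v,w)\subset\partial H(v,w)$. Attaching these handles along the two solid tori, and rounding corners equivariantly, gives oriented $S^1$-manifolds
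\[Y=([0,1]\times\Sigma)\cup-H(1,A),\qquad Y'=([0,1]\times\Sigma')\cup-H(q,A).\]
Both handles are $0$-framed, so the intersection forms of $Y$ and $Y'$ vanish. The incoming boundaries are $-\Sigma$ and $-\Sigma'$. Each outgoing boundary is the union of $\Sigma^\circ$ and $D^2\times S^1$. The formula for $\phi$ extends to an equivariant diffeomorphism between the two copies of $D^2\times S^1$. Together with the identity of $\Sigma^\circ$, it identifies the outgoing boundaries as oriented $S^1$-manifolds.

Glue $Y$ to $-Y'$ along this identification. The result has signature zero by Novikov additivity, and its only fixed points are the centres of the two handles. Removing small invariant balls around them leaves a manifold $N$ as in Lemma \ref{cobordism}, with
\[\partial N=(-\Sigma)\sqcup\Sigma'\sqcup\bS^3(1,A)\sqcup(-\bS^3(q,A)).\]
Therefore $-F_\Sigma+F_{\Sigma'}+\coth(x)\coth(Ax)-\coth(qx)\coth(Ax)=0$.
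\end{proof}

\begin{thebibliography}{GRW23}
\bibitem[AS68]{AS68} M.~F. Atiyah and I.~M. Singer, \emph{The index of elliptic operators. III}, Ann. of Math. (2) \textbf{87} (1968), 546--604.
\bibitem[BL74]{BL74} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--36.
\bibitem[Bot70]{Bot70} R.~Bott, \emph{On a topological obstruction to integrability}, Global Analysis, Proc. Sympos. Pure Math. XVI, Amer. Math. Soc., 1970, 127--131.
\bibitem[Can79]{Can79} J.~W. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. (2) \textbf{110} (1979), 83--112.
\bibitem[CHS57]{CHS57} S.~S. Chern, F.~Hirzebruch and J.-P. Serre, \emph{On the index of a fibered manifold}, Proc. Amer. Math. Soc. \textbf{8} (1957), 587--596.
\bibitem[Goo85]{Goo85} T.~G. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985), 187--215.
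\bibitem[GRW23]{GRW23} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. \textbf{802} (2023), 287--305; arXiv:2208.11507.
\bibitem[Hae71]{Hae71} A.~Haefliger, \emph{Homotopy and integrability}, Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971, 133--163.
\bibitem[Hae82]{Hae82} A.~Haefliger, \emph{Rational homotopy of the space of sections of a nilpotent bundle}, Trans. Amer. Math. Soc. \textbf{273} (1982), 609--620.
\bibitem[Hat83]{Hat83} A.~Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm{O}(4)$}, Ann. of Math. (2) \textbf{117} (1983), 553--607.
\bibitem[Kir69]{Kir69} R.~C. Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. (2) \textbf{89} (1969), 575--582.
\bibitem[Kol08]{Kol08} J.~Koll\'ar, \emph{Is there a topological Bogomolov--Miyaoka--Yau inequality?}, Pure Appl. Math. Q. \textbf{4} (2008), 203--236.
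\bibitem[KS77]{KS77} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton Univ. Press, 1977.
\bibitem[Mar26]{Mar26} S.~Maruyama, \emph{Weak boundedness of characteristic classes for foliated sphere bundles}, arXiv:2612.03386.
\bibitem[MM65]{MM65} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.
\bibitem[Mor84]{Mor84} S.~Morita, \emph{Nontriviality of the Gelfand--Fuchs characteristic classes of flat $S^1$-bundles}, Osaka J. Math. \textbf{21} (1984), 545--563.
\bibitem[Nar25]{Nar25} S.~Nariman, \emph{On invariants of foliated sphere bundles}, Comment. Math. Helv. (2025), doi:10.4171/CMH/607. Numbering refers to arXiv:2308.16310.
\bibitem[Pri24]{Pri24} N.~Prigge, \emph{A note on invariants of foliated $3$-sphere bundles}, arXiv:2409.06408.
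\end{thebibliography}
\end{document}
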